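# Langevin equations with an almost Lipschitz potential and no strong solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $dX_t=\nabla V(X_t)\,dt+dB_t$ when the potential $V$ is slightly rougher than Lipschitz. In dimension one, it is known to be strongly well posed as soon as $V$ is Hölder continuous of exponent greater than $1/2$. We show that this theorem has no analogue in any dimension $d\ge2$. We give an explicit potential, with modulus of continuity $r\log^{61}(1/r)$, for which the equation has a unique weak solution but no strong solution, from any starting point and on any time interval. In the plane, the conclusion persists when the potential is multiplied by a nonzero constant and an arbitrary bounded drift is added.

## 1. Introduction

### 1.1. An overview of strong solvability

By the theorems of Zvonkin [19] and Veretennikov [17], the equation
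$$dX_t=b(X_t)\,dt+dB_t,\qquad X_0=x\in\mathbb R^d,\tag{1.1}$$
has a pathwise unique strong solution for every bounded measurable drift $b$. Krylov and Röckner [11] extended this to drifts that are only sufficiently integrable. The equation also makes sense for distributional drifts of regularity above $-1/2$. In that range it is well posed in law in every dimension, see Flandoli, Issoglio and Russo [7] and Zhang and Zhao [18].

Whether such a solution is a function of the noise is a more delicate question. In dimension one, Bass and Chen [3] proved that it is, for drifts of regularity above $-1/2$. Related results cover stable noise [1], time-dependent drifts [4] and the Brox diffusion [10].

In higher dimension, negative results appeared only recently. For each $\alpha<0$, Hess-Childs and Rowan [9] constructed a drift in $L^\infty_tC^\alpha_x$ for which uniqueness holds in law but not pathwise. Luo and Zhao [15] found a drift in $L^\infty_tL^d_x$ with no strong solution. In both works the drift is divergence free and time dependent, and it is singular only at the initial time.

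These examples do not address the Langevin equation, in which $b=\nabla V$. This is the natural setting for an extension of the Bass–Chen theorem, since every one-dimensional drift is a gradient. There is also a reason to expect such an extension in low dimension. In the Kraichnan model, trajectories driven by an isotropic gradient field of Hölder exponent $H$ coalesce when $4H^2>d$, see Gawędzki and Vergassola [8] and Le Jan and Raimond [14]. This suggests that pathwise uniqueness could hold in dimensions two and three for all potentials close enough to Lipschitz.

We prove that it does not, even in the plane, and even when $V$ misses the Lipschitz class by only a power of a logarithm.

### 1.2. The potential and the mechanism

For $\beta\ge60$ and $x\in\mathbb R^2$, let
$$V_\beta(x)=\sum_{j\ge1}j^\beta2^{-j}\sin(2^jx_1)\cos(2^jj^{-2}x_2).\tag{1.2}$$
Splitting the sum at $2^j|x-y|=1$ gives
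$$|V_\beta(x)-V_\beta(y)|\le C|x-y|\log^{\beta+1}\frac1{|x-y|},\qquad |x-y|\le\tfrac12.\tag{1.3}$$
The $j$th term is a sum of two plane waves, whose directions $(1,\pm j^{-2})$ become parallel as $j$ grows.

Here is an informal account of the proof. Let $Z$ be the difference of two solutions driven by the same noise, and let $\ell=\log_2(1/|Z|)$. Over short times, $Z$ behaves like a martingale. Outside a thin sector around the second axis, its covariance is close to a multiple of $\mathrm{diag}(1,c\ell^{-4})$.

After stretching the second coordinate by a factor of order $\ell^2$, we therefore see a time-changed planar Brownian motion. The logarithm of its radius has no drift, so the contraction found in the isotropic model disappears to leading order. Meanwhile the clock of this logarithm runs at a speed that is a large power of $\ell$, and this allows $Z$ to leave the origin in finite time.

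To make this rigorous, we estimate the first three moments of an increment of $Z$ and test them against a Lyapunov function, as in Lamperti's method [13]. The separation of two trajectories through a central limit effect is also the basis of [9]. Our Lyapunov function is made of powers of a radius, with a small convex correction where the dynamics degenerates. Corrections by a power of the radius are used in [6, Section 2.5] to obtain submartingales near a Peano point. Here the relevant radius changes with the scale, and we handle this by taking an upper envelope.

The results are stated in Section 2. Section 3 describes the increments of $Z$, Section 4 constructs the Lyapunov function, and Section 5 completes the proof.

## 2. Setting and statements

### 2.1. Solutions

Let $(\Delta_j)_{j\ge-1}$ be the Littlewood–Paley blocks, and let $\mathcal C^\alpha$ be the space with norm $\|f\|_\alpha=\sup_j2^{j\alpha}\|\Delta_jf\|_\infty$. A function is called *smooth* if it is bounded together with all its derivatives. For $\lambda\ge1$, put $R_\lambda=(\lambda-\frac12\Delta)^{-1}$. We use the standard estimates [2, Chapter 2]
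$$\|\Delta_jR_\lambda f\|_\infty\le \frac{C\|\Delta_jf\|_\infty}{\lambda+4^j},\qquad \|gf\|_{-1/12}\le C\|g\|_{1/4}\|f\|_{-1/12}.\tag{2.1}$$
The first one implies
$$\|R_\lambda f\|_{5/4}\le C\lambda^{-1/3}\|f\|_{-1/12},\qquad \|R_\lambda f\|_\infty\le C\lambda^{-3/4}\|f\|_{-1/12}.\tag{2.2}$$

Let $b\in\mathcal C^{-1/12}$. For $\lambda$ large, depending only on a bound for $\|b\|_{-1/12}$, the operator $v\mapsto R_\lambda(b\cdot\nabla v)$ has norm at most $1/2$ on $\mathcal C^{5/4}$. Hence, for $f\in\mathcal C^{-1/12}$, the equation $\lambda v-\frac12\Delta v-b\cdot\nabla v=f$ has a unique solution $v=G_\lambda f$ in $\mathcal C^{5/4}$, and
$$v=R_\lambda(f+b\cdot\nabla v),\qquad \|v\|_{5/4}\le2\|R_\lambda f\|_{5/4}.\tag{2.3}$$
The solution depends continuously on $(b,f)$, and it is smooth when $b$ and $f$ are.

Put $u=G_\lambda b$ and $\Phi=\mathrm{id}+u$. We take $\lambda$ so large that $\|\nabla u\|_\infty\le1/2$, which makes $\Phi$ a diffeomorphism. Following [7], a *solution* of (1.1) is a continuous adapted process $X$, on a filtered probability space carrying a Brownian motion $B$, such that
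$$\Phi(X_t)=\Phi(x)+\lambda\int_0^tu(X_s)\,ds+\int_0^t\nabla\Phi(X_s)\,dB_s.\tag{2.4}$$
For smooth $b$, this is equivalent to (1.1) by Itô's formula. A solution is *strong* if it is adapted to the completed filtration of $B$.

We shall use the following case of the convergence theorem for stochastic integrals [12].

**(S)** Suppose that continuous adapted processes $Y^n$ satisfy
$$dY^n=\mu^n(Y^n+J^n)\,dt+\sigma^n(Y^n+J^n)\,dB.$$
Assume that the deterministic initial values converge, that $\mu^n,\sigma^n$ converge uniformly to bounded uniformly continuous functions $\mu,\sigma$, and that the adapted càdlàg processes $J^n$ tend to $0$ uniformly in probability. Then $(Y^n,B)$ is tight. Every limit point solves $dY=\mu(Y)dt+\sigma(Y)dB$, and $B$ is a Brownian motion in the joint filtration.

The next statement is essentially contained in [7, 18]. We recall the argument.

**Proposition 2.1.** *Let $b\in\mathcal C^{-1/12}$, and let $b^n$ be smooth with $b^n\to b$ in $\mathcal C^{-1/12}$.*

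*(i) A solution exists, and the law of $(X,B)$ is unique. It is the limit of the laws of $(X^n,B)$, where $X^n$ solves (1.1) with drift $b^n$. The notion of solution does not depend on $\lambda$.*

*(ii) Every solution satisfies $X_t=x+B_t+\lim_n\int_0^tb^n(X_s)\,ds$ in probability.*

*Proof.* Equation (2.4) is an Itô equation for $Y=\Phi(X)$. Its coefficients are bounded and uniformly continuous, and its diffusion matrix is uniformly invertible. The law of $Y$ is therefore unique [16], and $B$ can be recovered from $Y$. Existence and convergence follow from (S) and the continuity of $u$ in $b$. The limit law does not involve $\lambda$, and (2.4) is a property of the law of $(X,B)$. This proves (i).

For smooth $f$ and $v=G_\lambda f$, we have
$$\int_0^tf(X_s)\,ds=v(x)-v(X_t)+\lambda\int_0^tv(X_s)\,ds+\int_0^t\nabla v(X_s)\,dB_s.\tag{2.5}$$
Indeed, this is Itô's formula when the drift is smooth, and it passes to the limit by (i) and [12]. Take $f=b^n$. Then $v\to u$ in $\mathcal C^{5/4}$, and (2.4) gives (ii). ∎

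### 2.2. Statements

**Theorem 2.2.** *Let $\beta\ge60$ and $\eta\ne0$, and let $b_0:\mathbb R^2\to\mathbb R^2$ be bounded and measurable. Put $b=\eta\nabla V_\beta+b_0$. For every $x\in\mathbb R^2$, there are two solutions $X,X'$ of (1.1), starting from $x$ and driven by the same Brownian motion on the same filtered space, such that*
$$\mathbb P\big(X_s=X'_s\text{ for all }s\in[0,t]\big)=0\qquad\text{for every }t>0.$$

**Corollary 2.3.** *For every $d\ge2$, there is a bounded $V:\mathbb R^d\to\mathbb R$ with*
$$|V(x)-V(y)|\le C|x-y|\log^{61}\frac1{|x-y|},\qquad |x-y|\le\tfrac12,$$
*such that the following holds for $b=\nabla V$, for every starting point and every $t>0$.*

*(i) Equation (1.1) is well posed in law, but it has no strong solution on $[0,t]$.*

*(ii) For any smooth $b^n\to b$ in $\mathcal C^{-1/12}$, no subsequence of the corresponding solutions $X^n$, driven by a fixed Brownian motion, converges in probability in $C([0,t];\mathbb R^d)$.*

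Together with Veretennikov's theorem, this settles the question on the Hölder scale. For $d\ge2$, pathwise uniqueness holds for every Lipschitz potential, and it fails for a potential that belongs to every $C^\gamma$ with $\gamma<1$. Part (ii) shows that the failure does not come from the choice of definition (2.4).

In the plane, we may take $b_0=\nabla U$ in Theorem 2.2. Thus every Lipschitz potential $U$, confining or not, loses pathwise uniqueness under the arbitrarily small perturbation $\eta V_\beta$.

**Remark 2.4.** The exponent $61$ is not optimized. We do not determine the smallest power of the logarithm for which Corollary 2.3 holds.

**Notation.** From now on, $d=2$ and $b$ is as in Theorem 2.2, unless stated otherwise. The constants $c,C>0$ depend only on $\beta$, $\eta$ and $\|b_0\|_\infty$. We write
$$k_j^\pm=(1,\pm j^{-2}),\qquad \xi_j^\pm=2^jk_j^\pm,\qquad P_j^\pm=\frac{k_j^\pm\otimes k_j^\pm}{|k_j^\pm|^2},$$
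so that $V_\beta(x)=\frac12\sum_{j,\pm}j^\beta2^{-j}\sin(\xi_j^\pm\cdot x)$. Let $V^N$ be the sum over $j\le N$, and put
$$b_0^N=\sum_{j\le N}\Delta_jb_0,\qquad b^N=\eta\nabla V^N+b_0^N.$$
These drifts are smooth, they converge to $b$ in $\mathcal C^{-1/12}$, and $\|\Delta_jb^N\|_\infty\le C(j+2)^\beta$.

## 3. Two solutions over a short time

For a small vector $z\ne0$, set
$$r=|z|,\qquad \ell=\log_2\frac1r,\qquad \delta=\ell^{-17},\qquad \Theta=\ell^{\beta+1},\qquad h=h(z)=\delta^2\Theta^{-2}.\tag{3.1}$$
We show that, over a time $h$, the difference of two solutions is nearly centered and has covariance close to $hA(z)$, where
$$A(z)=\eta^2\sum_{j\ge1}\sum_\pm j^{2\beta}4^{-j}\big(1-\cos(\xi_j^\pm\cdot z)\big)P_j^\pm.\tag{3.2}$$

### 3.1. Two estimates on dyadic blocks

**Lemma 3.1.** *Suppose that $\|\Delta_jf\|_\infty\le(j+2)^\alpha$ for all $j$, where $0\le\alpha\le\beta$.*

*(i) For $g\in\mathcal C^{1/4}$, we have $\|\Delta_j(gf)\|_\infty\le C\|g\|_{1/4}(j+2)^\alpha$.*

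*(ii) For $\lambda\ge1$, $r\le1/4$ and $y,y'\in\mathbb R^2$,*
$$|\nabla R_\lambda f(y)-\nabla R_\lambda f(y')|\le C\ell^{\alpha+1}\big(|y-y'|+r^2\big).$$

*Proof.* Put $g_i=\sum_{m\le i-2}\Delta_mg$ and write $gf=\sum_ig_i\Delta_if+\sum_i(g-g_i)\Delta_if$. The $i$th term of the first sum has spectrum in an annulus of size $2^i$, so only boundedly many terms contribute to each block. The second sum converges uniformly, because $\|g-g_i\|_\infty\le C2^{-i/4}\|g\|_{1/4}$. This proves (i).

By (2.1), the $j$th block of $\nabla R_\lambda f$ has Lipschitz constant at most $C(j+2)^\alpha$ and supremum at most $C2^{-j}(j+2)^\alpha$. Using the first bound for $j\le2\ell$ and the second for $j>2\ell$ gives (ii). ∎

### 3.2. Moments of an increment

Let $X,X'$ solve (1.1) with the smooth drift $b^N$ and the same noise, from two points $x,x'$ with $x-x'=z$. Put
$$Z_t=X_t-X_t',\qquad \zeta_t=Z_t-z,\qquad \tau=h\wedge\inf\{t:|\zeta_t|\ge r/2\}.\tag{3.3}$$

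**Proposition 3.2.** *For $r$ small enough, uniformly in $x$ and in $N\ge2\ell$,*
$$|\mathbb E\zeta_\tau|\le Cr\delta^3,\qquad \big|\mathbb E[\zeta_\tau\otimes\zeta_\tau]-hA(z)\big|\le Cr^2\delta^3,\qquad \mathbb E|\zeta_\tau|^3\le Cr^3\delta^3.$$

*Proof. First step.* Take $\lambda=1/h=\ell^{2\beta+36}$. Since $\beta\ge60$, we have $\lambda^{-1/3}\le\ell^{-52}\le\delta^3$. Let $G_\lambda$ be the resolvent associated with $b^N$, and let $u=G_\lambda b^N$. By (2.2) and (2.3), $\|u\|_{5/4}\le C\delta^3$.

Subtract the identities (2.4) for $X$ and $X'$. For $t\le\tau$, we have $|Z_t|\le3r/2$ and $\lambda t\le1$, so
$$\Big|\zeta_t-\int_0^t\Sigma_s\,dB_s\Big|\le Cr\delta^3,\qquad\text{where}\quad \Sigma_s=\nabla u(X_s)-\nabla u(X'_s).\tag{3.4}$$
Lemma 3.1, applied to $u=R_\lambda(b^N+b^N\cdot\nabla u)$, gives $|\Sigma_s|\le C\Theta r$ for $s\le\tau$. Since $\Theta\sqrt h=\delta$, the Burkholder–Davis–Gundy inequality yields
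$$\mathbb E\sup_{t\le\tau}|\zeta_t|^3\le Cr^3\delta^3,\qquad\text{and hence}\qquad \mathbb P(\tau<h)\le C\delta^3.\tag{3.5}$$
The first and third claims follow from (3.4) and (3.5). We also obtain
$$\mathbb E[\zeta_\tau\otimes\zeta_\tau]=\mathbb E\int_0^\tau\Sigma_s\Sigma_s^\top\,ds+O(r^2\delta^3).\tag{3.6}$$

*Second step.* We replace $\Sigma$ by an explicit expression. Define
$$M(y)=-\eta\sum_{j\le N}\sum_\pm j^\beta2^{-j}\sin(\xi_j^\pm\cdot y)P_j^\pm,\qquad D(y)=M(y)-M(y-z).$$
The matrix $\nabla u-M$ is the sum of three terms:

* The term $\nabla R_\lambda(b^N\cdot\nabla u)$. By Lemma 3.1, its increments at distance at most $3r/2$ are $O(\delta^3\Theta r)$.
* The term $\nabla R_\lambda b_0^N$. By Lemma 3.1(ii) with $\alpha=0$, these increments are $O(\ell r)$.
* The term $\eta\nabla R_\lambda\nabla V^N-M$. It is obtained by multiplying the mode $\xi$ of $M$ by $-2\lambda/(2\lambda+|\xi|^2)$. Its Lipschitz constant is thus at most $C\sum_jj^\beta\lambda/(\lambda+4^j)\le C(\log\lambda)^{\beta+1}$.

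All three contributions are $O(\delta\Theta r)$. Moreover, splitting the sum at $j=2\ell$ shows that $|M(y)-M(y')|\le C\Theta(|y-y'|+r^2)$. Since $X'_s=X_s-z-\zeta_s$, we get, for $s\le\tau$,
$$|D(X_s)|\le C\Theta r,\qquad |\Sigma_s-D(X_s)|\le C\Theta(|\zeta_s|+\delta r).$$
By (3.5) and $h\Theta^2=\delta^2$,
$$\mathbb E\int_0^\tau\Sigma_s\Sigma_s^\top\,ds=\mathbb E\int_0^\tau(DD^\top)(X_s)\,ds+O(r^2\delta^3).\tag{3.7}$$

*Third step.* We now average over the position of $X$. We have
$$D(y)=-2\eta\sum_{j\le N}\sum_\pm j^\beta2^{-j}\sin\big(\tfrac12\xi_j^\pm\cdot z\big)\cos\big(\xi_j^\pm\cdot(y-\tfrac12z)\big)P_j^\pm.$$
Hence $DD^\top$ is a trigonometric polynomial in $y$. Its constant term $A^N(z)$ is the sum (3.2) restricted to $j\le N$.

Each pair of modes, with indices $j$ and $j'$, contributes at most four nonconstant exponentials $e_\xi(y)=e^{i\xi\cdot y}$, with coefficients $O(r^2j^\beta j'^\beta)$. Their frequencies satisfy
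$$|\xi|\ge2^{J-1}J^{-2},\qquad J=\max(j,j').\tag{3.8}$$
Indeed, the first coordinate of $\xi$ has modulus at least $2^{J-1}$, except when $\xi=\pm(\xi_j^+-\xi_j^-)=\pm(0,2^{j+1}j^{-2})$.

Let $v=G_\lambda e_\xi$. Since $R_\lambda e_\xi=(\lambda+|\xi|^2/2)^{-1}e_\xi$, (2.3) gives $\|v\|_{5/4}\le C|\xi|^{-1/2}$. Then (2.1)–(2.3) give
$$\|v\|_\infty\le(\lambda+|\xi|^2/2)^{-1}+C\lambda^{-3/4}\|v\|_{5/4}\le C\lambda^{-3/4}|\xi|^{-1/2}.$$
We stop (2.5) at $\tau$ and use $\lambda\tau\le1$ to get
$$\Big|\mathbb E\int_0^\tau e_\xi(X_s)\,ds\Big|\le3\|v\|_\infty\le C\delta^3|\xi|^{-1/2}.$$
By (3.8), the series $\sum j^\beta j'^\beta|\xi|^{-1/2}$ converges. Therefore
$$\mathbb E\int_0^\tau(DD^\top)(X_s)\,ds=A^N(z)\,\mathbb E\tau+O(r^2\delta^3).\tag{3.9}$$

*Conclusion.* We have $|A^N(z)|\le C\Theta^2r^2$, and $0\le h-\mathbb E\tau\le Ch\delta^3$ by (3.5). Since $N\ge2\ell$, we also have $|A^N(z)-A(z)|\le C\ell^{2\beta}r^4$. The second claim now follows from (3.6), (3.7) and (3.9). ∎

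## 4. An anisotropic Lyapunov function

This section is deterministic. We build a function that vanishes at the origin and that is touched from below, at each nearby point, by a strict subsolution of the operator $\mathrm{tr}(A\nabla^2\,\cdot\,)$.

### 4.1. The covariance in stretched coordinates

Put $\kappa^2=(2\beta-3)/(2\beta+1)$ with $\kappa>0$. For $L\ge1$, introduce the coordinates
$$y=(y_1,y_2)=(z_1,\kappa L^2z_2),\qquad \rho=|y|.$$
In these coordinates, $A(z)$ becomes the nonnegative symmetric matrix $a$ with entries
$$a_{11}=A_{11}(z),\qquad a_{12}=\kappa L^2A_{12}(z),\qquad a_{22}=\kappa^2L^4A_{22}(z).$$
We say that $z$ and $L$ are *matched* if $|L-\log_2(1/\rho)|\le4$.

**Lemma 4.1.** *Suppose that $z$ and $L$ are matched and that $L$ is large.*

*(i) We have $a_{11}\ge cL^{2\beta+1}(y_1^2+L^{-8}y_2^2)$, and $a_{22}\le C_1a_{11}$ for a constant $C_1$.*

*(ii) If $|y_1|\ge L^{-2}\rho$, there is a number $\nu$ with $|\nu-\log_2(1/|y_1|)|\le6$ such that*
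$$|a_{12}|\le CL^{-2}a_{11},\qquad \frac{a_{22}}{a_{11}}=\Big(\frac L\nu\Big)^4\big(1+O(L^{-2})\big).$$

*Proof.* By (3.2),
$$A_{11}(z)=\eta^2\sum_{j,\pm}\frac{j^{2\beta}4^{-j}}{1+j^{-4}}\Big(1-\cos\big(2^j(z_1\pm j^{-2}z_2)\big)\Big).$$
The sums for $A_{12}$ and $A_{22}$ carry the extra factors $\pm j^{-2}$ and $j^{-4}$. In all three sums, the terms with $j>2L$ contribute $O(L^{2\beta}\rho^4)$. Since $\rho\le2^{4-L}$, this is negligible in every estimate below.

*First step.* For $j\le L-5$, the argument of the cosine has modulus at most $1$. Keeping these terms and summing over both signs gives
$$a_{11}\ge c\sum_{j\le L-5}j^{2\beta}(z_1^2+j^{-4}z_2^2)\ge cL^{2\beta+1}(z_1^2+L^{-4}z_2^2).$$
On the other hand, $1-\cos s\le s^2/2$ gives
$$a_{22}\le CL^4\sum_{j\le2L}j^{2\beta-4}(z_1^2+j^{-4}z_2^2)+CL^{2\beta+4}\rho^4\le CL^{2\beta+1}(z_1^2+L^{-4}z_2^2).$$
This proves (i).

*Second step.* If $|y_1|\ge L^{-2}\rho$, then $|z_2|\le C|z_1|$. We use $|\cos(s+s')-\cos s|\le|s'|(|s|+|s'|)$. For $\alpha\in\{2\beta,2\beta-2,2\beta-4\}$, it gives
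$$\sum_{j\le2L}j^\alpha4^{-j}\big|\cos\big(2^j(z_1\pm j^{-2}z_2)\big)-\cos(2^jz_1)\big|\le CL^{\alpha-1}z_1^2.$$
Let $S_\alpha(s)=\sum_{j\ge1}j^\alpha4^{-j}(1-\cos2^js)$. By Lemma A.1,
$$S_\alpha(z_1)=\frac{z_1^2\,\nu^{\alpha+1}}{2(\alpha+1)}\big(1+O(L^{-2})\big),$$
where $\nu$ is as in the statement and does not depend on $\alpha$. In particular $\nu=L+O(\log L)$. Removing the factor $(1+j^{-4})^{-1}$ changes the sum with exponent $\alpha$ by $O(L^{\alpha-3}z_1^2)$. Therefore
$$A_{11}=2\eta^2S_{2\beta}(z_1)\big(1+O(L^{-2})\big),\qquad A_{22}=2\eta^2S_{2\beta-4}(z_1)\big(1+O(L^{-2})\big).$$
In $A_{12}$ the two signs cancel when $z_2=0$, so $|A_{12}|\le CL^{2\beta-3}z_1^2$. Claim (ii) follows from the choice of $\kappa$. ∎

### 4.2. A subsolution at each scale

Fix $\Lambda=3(C_1+2)$. For $L\ge1$, define
$$n_L(z)=\rho+\Lambda L^{-2}m,\qquad m=\sqrt{y_1^2+L^{-4}y_2^2}=\sqrt{z_1^2+\kappa^2z_2^2},$$
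and
$$\Psi_L(z)=L^{-40}\,n_L(z)^p,\qquad p=\frac{40}{L\ln2}.$$
The term $m$ supplies additional convexity in the thin sector that Lemma 4.1(ii) leaves out.

**Lemma 4.2.** *If $z$ and $L$ are matched and $L$ is large, then*
$$\mathrm{tr}\big(A(z)\nabla^2\Psi_L(z)\big)\ge cL^{2\beta-8}\Psi_L(z).$$

*Proof.* We differentiate in the coordinates $y$ and write $a[w]=w\cdot aw$. The left side equals $p\,\Psi_L\,n_L^{-2}Q$, where
$$Q=n_L\,\mathrm{tr}(a\nabla^2n_L)-(1-p)\,a[\nabla n_L].$$
Since $\rho\le n_L\le2\rho$ for large $L$, it suffices to prove $Q\ge cL^{2\beta-7}\rho^2$.

Let $e=y/\rho$ and $e'=(-y_2,y_1)/\rho$. Then
$$\nabla^2\rho=\frac{e'\otimes e'}\rho,\qquad \nabla^2m=\frac{L^{-4}\rho^2}{m^3}\,e'\otimes e',\qquad |\nabla n_L-e|\le\Lambda L^{-2}.$$
With $a_{22}\le C_1a_{11}$, this gives
$$Q\ge\Big(1+\frac{\Lambda L^{-6}\rho^3}{m^3}\Big)a[e']-(1-p)\,a[e]-CL^{-2}a_{11}.\tag{4.1}$$

*First case: $|y_1|\le L^{-2}\rho$.* Here $m^2\le2L^{-4}\rho^2$, so the factor in front of $a[e']$ is at least $1+\Lambda/3=C_1+3$. Since $|a_{12}|\le\sqrt{C_1}\,a_{11}$, we have $a[e']=(1+o(1))a_{11}$. Also $a[e]\le(1+C_1)a_{11}$. Hence $Q\ge a_{11}$, and Lemma 4.1(i) gives $a_{11}\ge cL^{2\beta-7}\rho^2$.

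*Second case: $|y_1|\ge L^{-2}\rho$.* The number $\nu$ of Lemma 4.1(ii) satisfies
$$L-10\le\nu\le L+2\log_2L+10,$$
and $\nu\le L+11$ if $|y_1|\ge|y_2|$. For large $L$, we deduce that $a_{22}/a_{11}=1+o(1)$, that $a_{22}/a_{11}\le1+45/L$, and that $a_{22}/a_{11}\ge1-45/L$ whenever $|y_1|\ge|y_2|$. Considering both signs of $y_2^2-y_1^2$, we obtain
$$a[e']-a[e]=\frac{(a_{11}-a_{22})(y_2^2-y_1^2)-4a_{12}y_1y_2}{\rho^2}\ge-\Big(\frac{45}L+\frac C{L^2}\Big)a_{11}.$$
Moreover $a[e]=(1+o(1))a_{11}$ and $p\ge57/L$. By (4.1), $Q\ge10a_{11}/L$. Finally, Lemma 4.1(i) gives $a_{11}\ge cL^{2\beta-3}\rho^2$ in this case. ∎

### 4.3. The upper envelope

Define
$$\phi(z)=\sup_{L\ge1}\Psi_L(z).$$
This function is lower semicontinuous, and $\phi(0)=0$.

**Lemma 4.3.** *For $z\ne0$ small, the supremum is attained at some $L$ that is matched with $z$. As $z\to0$,*
$$L/\ell\to1,\qquad \phi(z)=\big(e^{-40}+o(1)\big)\ell^{-40}.\tag{4.2}$$
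*For this value of $L$, and with derivatives taken in the original coordinates,*
$$\sup_{|w-z|\le r/2}|\nabla^k\Psi_L(w)|\le C\phi(z)\,\ell^{2k}r^{-k},\qquad k=1,2,3.\tag{4.3}$$

*Proof.* Put $\ell_L=\log_2(1/n_L(z))$, so that $\ln\Psi_L=-40\ln L-40\ell_L/L$. Then
$$\partial_L\ln\Psi_L=40L^{-2}\big(\ell_L-L-L\,\partial_L\ell_L\big).$$
Each of the two terms of $n_L$ has logarithmic derivative in $L$ of modulus at most $2/L$. Thus $|L\,\partial_L\ell_L|\le2/\ln2<3$. We also have
$$\kappa|z|\le n_L(z)\le(1+\Lambda)L^2|z|.\tag{4.4}$$

For small $z$, the function $L\mapsto\Psi_L(z)$ is increasing at $L=1$ and tends to $0$ at infinity. It therefore has an interior maximum, at which $|\ell_L-L|\le3$. By (4.4), $|L-\ell|\le2\log_2L+C$, which proves (4.2). Since $1\le n_L/\rho\le1+\Lambda L^{-2}$, the pair $(z,L)$ is matched for small $z$.

For $|w-z|\le r/2$, the explicit form of $n_L$ and (4.4) give $|\nabla^k\ln n_L(w)|\le CL^{2k}r^{-k}$. They also give $\Psi_L(w)\le(CL^2)^p\Psi_L(z)\le C\phi(z)$. This proves (4.3). ∎

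## 5. Leaving the diagonal: proof of Theorem 2.2

### 5.1. The gain in one step

**Proposition 5.1.** *There is $r_0>0$ such that, with the notation (3.3), for $0<|z|\le r_0$ and $N\ge2\ell$,*
$$\mathbb E\,\phi(Z_\tau)\ge\phi(z)+h(z).$$

*Proof.* Take $L$ from Lemma 4.3. Then $\phi\ge\Psi_L$ everywhere, with equality at $z$. We apply Taylor's formula to $\Psi_L$, recalling that $|\zeta_\tau|\le r/2$. By Proposition 3.2 and (4.3),
$$\mathbb E\,\phi(Z_\tau)-\phi(z)\ge\frac h2\,\mathrm{tr}\big(A(z)\nabla^2\Psi_L(z)\big)-C\phi(z)\ell^6\delta^3.$$
By Lemma 4.2, the first term is at least $ch\ell^{2\beta-8}\phi(z)=c\delta^2\ell^{-10}\phi(z)$. The error term equals $C\delta^2\ell^{-11}\phi(z)$, which is smaller by a factor of order $\ell$. Using (4.2), we conclude that the gain is at least $ch\ell^{2\beta-48}$. This exceeds $h$ for small $r$. ∎

### 5.2. A vanishing perturbation

Fix $x\in\mathbb R^2$ and a small $\varepsilon>0$. Put $\ell_\varepsilon=\log_2(1/\varepsilon)$, $N=\lceil2\ell_\varepsilon\rceil$ and $z_*=(\sqrt\varepsilon,0)$. Let $X^\varepsilon$ solve (1.1) with drift $b^N$ from $x$.

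We construct a second process $X'^\varepsilon$, driven by the same Brownian motion, together with stopping times $T_i$ and vectors $z_i=X^\varepsilon_{T_i}-X'^\varepsilon_{T_i}$. Start with $T_0=0$ and $z_0=z_*$. As long as $|z_i|<r_0$, proceed as follows.

1. From time $T_i$, let $X'^\varepsilon$ follow the equation with drift $b^N$ for the duration $\tau$ of (3.3), computed with $z=z_i$. Call the final time $T_{i+1}$.
2. If the distance between the two processes is then less than $\varepsilon$, move $X'^\varepsilon$ so that their difference equals $z_*$. We call this a *reset*.

Once $|z_i|\ge r_0$, let $X'^\varepsilon$ follow the equation with no further resets. The construction is well defined because $b^N$ is smooth. All the $z_i$ satisfy $|z_i|\ge\varepsilon$, so Proposition 5.1 applies at every step.

Each reset moves $X'^\varepsilon$ by at most $2\sqrt\varepsilon$. By (4.2), it increases $\phi$ by at least $c\ell_\varepsilon^{-40}$. Let $K_i$ be the number of resets up to time $T_i$. By Proposition 5.1 and the strong Markov property, the sequence
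$$\phi(z_i)-\sum_{i'<i}h(z_{i'})-c\,\ell_\varepsilon^{-40}K_i$$
is a submartingale until the procedure stops.

For $\sqrt\varepsilon<r\le r_0$, let $I_r$ be the first index with $|z_i|\ge r$. Up to and including that index, $|z_i|\le3r/2$. Optional stopping and monotone convergence give
$$\mathbb E\Big[\sum_{i<I_r}h(z_i)+c\,\ell_\varepsilon^{-40}K_{I_r}\Big]\le\bar\phi(r):=\sup_{|z|\le3r/2}\phi(z).\tag{5.1}$$
Since $h$ is bounded below on $\{\varepsilon\le|z|\le r_0\}$, the index $I_r$ is almost surely finite. Also $T_{I_r}\le\sum_{i<I_r}h(z_i)$. Markov's inequality then yields
$$\mathbb P\Big(\sup_{s\le t}|X^\varepsilon_s-X'^\varepsilon_s|\ge r\Big)\ge1-\frac{\bar\phi(r)}t.\tag{5.2}$$
Taking $r=r_0$ in (5.1), we see that the total displacement caused by the resets has expectation at most $C\sqrt\varepsilon\,\ell_\varepsilon^{40}$. This tends to $0$ with $\varepsilon$.

### 5.3. Conclusion

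*Proof of Theorem 2.2.* Fix a large $\lambda$, independent of $\varepsilon$. Let $\Phi^\varepsilon$ and $\Phi$ be the maps of Section 2.1 associated with $b^N$ and $b$. Then $\Phi^\varepsilon-\Phi\to0$ in $\mathcal C^{5/4}$. Let $J^\varepsilon_t$ be the sum of the jumps of $\Phi^\varepsilon(X'^\varepsilon)$ up to time $t$. By Section 5.2, $\mathbb E\sup_t|J^\varepsilon_t|\to0$.

By Itô's formula, the pair
$$\big(\Phi^\varepsilon(X^\varepsilon),\ \Phi^\varepsilon(X'^\varepsilon)-J^\varepsilon\big)$$
satisfies the assumptions of (S), with the perturbation $(0,J^\varepsilon)$. Along a subsequence, it converges in law, jointly with $B$, to a pair $(\Phi(X),\Phi(X'))$. Both $X$ and $X'$ satisfy (2.4), with the same starting point $x$ and the same Brownian motion.

Passing to the limit in (5.2), we get
$$\mathbb P\Big(\sup_{s\le t}|X_s-X'_s|\ge r/2\Big)\ge1-\frac{\bar\phi(r)}t,\qquad 0<r\le r_0,\quad t>0.$$
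By (4.2), $\bar\phi(r)\to0$ as $r\to0$. Hence $\sup_{s\le t}|X_s-X'_s|>0$ almost surely, for every $t>0$. ∎

*Proof of Corollary 2.3.* Take $V(x)=V_{60}(x_1,x_2)$ on $\mathbb R^d$. The modulus of continuity is (1.3), and well-posedness in law is Proposition 2.1. The map $\Phi$ acts only on the first two coordinates. We may therefore append the same independent $(d-2)$-dimensional Brownian motion to the two solutions of Theorem 2.2. This gives solutions $X,X'$ in $\mathbb R^d$ that almost surely differ on $[0,t]$.

The rest is the usual dual Yamada–Watanabe argument, see [5]. Suppose that some solution equals a measurable function $F(B)$ on $[0,t]$. Since the law of the pair formed by a solution and its noise is unique, both $X$ and $X'$ equal $F(B)$ on $[0,t]$. This is a contradiction, and (i) follows.

If a subsequence of $X^n$ converged in probability, its limit would be a measurable function of $B$. By Proposition 2.1(i), this limit would have the same joint law with $B$ as a solution, which gives the same contradiction. This proves (ii). ∎

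## Appendix

**Lemma A.1.** *For $s\ne0$ small, put $n=\log_2(1/|s|)$. There is a number $\theta=\theta(s)\in[-6,6]$ such that, for every $\alpha\ge2$,*
$$\sum_{j\ge1}j^\alpha4^{-j}(1-\cos2^js)=\frac{s^2\,(n+\theta)^{\alpha+1}}{2(\alpha+1)}\big(1+O_\alpha(n^{-2})\big).$$

*Proof.* The left side equals $\frac{s^2}2\sum_{j\ge1}j^\alpha g(j-n)$, where $g(w)=2\cdot4^{-w}(1-\cos2^w)$. Put $g_0=g-\mathbf 1_{(-\infty,0]}$. Then $|g_0(w)|\le4^w/12$ for $w\le0$, and $|g_0(w)|\le4^{1-w}$ for $w>0$. Hence $\theta_0=\sum_{j\in\mathbb Z}g_0(j-n)$ satisfies $|\theta_0|\le\frac19+\frac{16}3$. The exponential decay of $g_0$ also gives
$$\sum_{j\ge1}j^\alpha g_0(j-n)=\theta_0n^\alpha+O_\alpha(n^{\alpha-1}).$$
Let $\{n\}$ be the fractional part of $n$. By the Euler–Maclaurin formula,
$$\sum_{1\le j\le n}j^\alpha=\frac{n^{\alpha+1}}{\alpha+1}+\big(\tfrac12-\{n\}\big)n^\alpha+O_\alpha(n^{\alpha-1}).$$
The claim follows with $\theta=\theta_0+\frac12-\{n\}$. ∎
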